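\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\an}[1]{\langle #1 \rangle}

\begin{document}

\title{Decay of time correlations at fixed nonlinearity for the truncated Benjamin-Bona-Mahony equation and for anharmonic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the correlations between a random solution to the Benjamin-Bona-Mahony (BBM) equation and its initial datum, in infinite volume and at fixed nonlinearity. In equilibrium, with an arbitrarily high smooth frequency cutoff, we prove that any nonzero nonlinearity destroys the oscillations of the correlations. The frequency spectrum of each mode is absolutely continuous away from zero, and the flow is mixing in every moving frame. The same method gives the decay of the momentum correlations for a family of Fermi-Pasta-Ulam-Tsingou chains, and weaker results for BBM without cutoff.
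\end{abstract}

\section{Introduction}

In wave turbulence, a random solution to a nonlinear dispersive equation is pictured as a gas of waves. Each wave oscillates at nearly its linear frequency, and the interactions are supposed to give it a finite lifetime. We examine this last assertion for the BBM equation \cite{BBM}
\begin{equation}\label{BBM}
\partial_t u+W(u+\varepsilon u^2)=0,\qquad W=(1-\partial_x^2)^{-1}\partial_x ,
\end{equation}
on $L\T=\R/2\pi L\Z$, with a Gaussian initial datum. The relevant quantity is
\[
n_L(t,\xi)=\E\big(\overline{\hat u(0,\xi)}\,\hat u(t,\xi)\big).
\]
For $\varepsilon=0$, it oscillates forever at the frequency $\xi/(1+\xi^2)$. The question is whether oscillations can persist when $\varepsilon\neq0$ and $L=\infty$.

Such correlations have been studied when the nonlinearity goes to $0$. De Suzzoni \cite{dS23} lets $\varepsilon\to0$ and then $L\to\infty$, avoiding some algebraic values of $L$. She finds that at times of order $\varepsilon^{-2}$ the nonlinearity only adds a phase to $n_L$. Lukkarinen and Spohn \cite{LS} take the limits in the other order, for the Schr\"odinger equation on $\Z^d$ with $d\geq4$, and find an exponential damping for short kinetic times. The derivations of the wave kinetic equation by Deng and Hani \cite{DH1,DH2}, and the one-dimensional results of Vassilev and Wu \cite{VW} on shorter time scales, also require a vanishing nonlinearity.

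The underlying problem is the decay of the correlations at a \emph{fixed} nonlinearity. In the introduction of \cite{LS} it is described as out of reach for any nonlinear wave equation. There has been progress in the integrable case: the white noise KdV flow on the line, built by Killip, Murphy and Vi\c{s}an \cite{KMV}, was very recently shown to be mixing \cite{KdVmix}. Without integrability, one has ergodicity along almost every ray of space-time \cite{AD}, which also holds for linear flows, and lower bounds on diffusion constants \cite{Prosen,Doyon}. Neither says that a mode of given wavenumber stops oscillating.

Here, we prove that it does, for every $\varepsilon\neq0$, for BBM with an ultraviolet cutoff (in \cite{LS}, the lattice plays the role of the cutoff). We also treat a family of anharmonic chains, for which no modification is needed. To our knowledge, these are the first results of this kind for non-integrable deterministic wave systems.

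\subsection{Framework and results}

We say that a function $h$ is \emph{localised} if for every $a<1$ we have $|h(x)|\leq C_ae^{-|x|^a}$. We fix an even, compactly supported function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$, whose inverse Fourier transform $\check\chi$ is localised. Such functions exist, see \cite[Sections 1.3 and 1.4]{Hor}. For $N\in[1,\infty]$, we set
\[
\varphi_N(\xi)=\frac{\chi(\xi/N)}{1+i\xi},\qquad \omega_N(\xi)=\xi|\varphi_N(\xi)|^2,
\]
and we write $W_N$ for the Fourier multiplier by $i\omega_N$. We consider
\begin{equation}\label{BBMN}
\partial_tu_L+W_N(u_L+\varepsilon u_L^2)=0,\qquad
u_L(0,x)=\sum_{n\in\Z}g_n\,\varphi_N\Big(\frac nL\Big)\frac{e^{inx/L}}{\sqrt{2\pi L}} .
\end{equation}
The $(g_n)_{n\geq0}$ are independent centred Gaussian variables of variance $1$, real for $n=0$ and complex otherwise, and $g_{-n}=\bar g_n$. We have $W_N=W$ on the frequencies $|\xi|\leq N$. For $N=\infty$, this is \eqref{BBM} with the invariant measure of \cite{dS11,dS23}, except that we keep the zero mode. Changing $u$ into $-u$, we may assume that $\varepsilon\in(0,\varepsilon_0]$, where $\varepsilon_0$ is fixed and \emph{arbitrary}.

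As $L\to\infty$, the field $u_L$ converges to a solution $u$ on the line, stationary in space and time (Proposition \ref{prop:line}). A \emph{local observable} $F$ is a real polynomial in the values of the field at finitely many points. We set $F(t,x)=F(u(t,\cdot+x))$ and
\[
C_{F,G}(t,x)=\Cov\big(F(0,0),G(t,x)\big),\qquad \hat C_{F,G}(t,\xi)=\int e^{-i\xi x}C_{F,G}(t,x)\,dx .
\]
We write $u$, $u^2$ and $f=u+\varepsilon u^2$ for the corresponding observables at the point $0$. The function $n(t,\xi)=\hat C_{u,u}(t,\xi)$ is the limit of $n_L(t,\xi)$.

\begin{theorem}\label{th:main}
Let $F,G$ be local observables, $j\geq1$ and $\delta>0$. There exists $C$ such that for all $N\in[1,\infty)$, all $\varepsilon\in(0,\varepsilon_0]$, all $\xi\in\R$ and all $t\geq1$,
\[
\big|\partial_t^j\hat C_{F,G}(t,\xi)\big|\leq C\Big(\frac{N+\varepsilon^{-2}}{t^{1-\delta}}\Big)^{j/2}.
\]
\end{theorem}

This is false for $\varepsilon=0$. It implies that the nonlinearity broadens the dispersion relation.

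\begin{corollary}\label{cor:spec}
Let $N<\infty$ and $\delta>0$. For all $\xi$, we have
\[
n(t,\xi)=Z(\xi)+\int e^{-it\nu}S(\xi,\nu)\,d\nu,
\]
where $Z(\xi)\geq0$, and $S(\xi,\cdot)$ is nonnegative, integrable and smooth on $\R^*$, with
\[
S(\xi,\nu)\leq C_\delta|\n u|^{-3}(N+\varepsilon^{-2})^{1+\delta}.
\]
If $\omega_N(\xi)\neq0$, then $Z(\xi)\leq\varepsilon^2/2$, and for all $t\geq1$,
\[
|n(t,\xi)|\leq\frac{\varepsilon^2}2+\frac{C_\delta}{|\omega_N(\xi)|}\Big(\frac{N+\varepsilon^{-2}}{t^{1-\delta}}\Big)^{1/2},
\qquad
|\hat C_{f,f}(t,\xi)|\leq\frac{C_\delta}{\omega_N(\xi)^2}\,\frac{N+\varepsilon^{-2}}{t^{1-\delta}} .
\]
\end{corollary}

In particular, $n(t,\xi)$ converges as $t\to\infty$. If $N\leq\varepsilon^{-2}$, it becomes small shortly after the time $\varepsilon^{-2}$ considered in \cite{dS23}, and it remains small at all later times.

\begin{corollary}\label{cor:mix}
Let $N<\infty$. For every $c\neq0$, the measure-preserving flow $u(0,\cdot)\mapsto u(t,\cdot+ct)$ has absolutely continuous spectrum on the orthogonal of the constants. In particular, it is mixing. For $c=0$, the spectrum is absolutely continuous on the orthogonal of the invariant functions.
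\end{corollary}

Our second model is the chain
\begin{equation}\label{chain}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}),\qquad V(r)=\frac{r^{2m}}{2m},\quad m\geq2,
\end{equation}
for $x\in\Z$ and $m$ an integer. Up to a translation of $r$ and a change of units, the case $m=2$ is the Fermi-Pasta-Ulam-Tsingou chain with potential $\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4$ and $\alpha^2=3\beta$. In equilibrium, the pairs $(r_x,p_x)$ are independent, with density proportional to $\exp(-(p^2/2+V(r)+Pr)/T)$. We define $\hat C_{F,G}$ as before, with a sum over $x$.

\begin{theorem}\label{th:chain}
For all $T>0$ and $P\in\R$, all local observables $F,G$, all $j\geq1$ and $\delta>0$, there exists $C$ such that for $t\geq1$,
\[
\sup_\xi|\partial_t^j\hat C_{F,G}(t,\xi)|\leq Ct^{-j/2+\delta},\qquad
\sup_{x\in\Z}\big|\E(p_0(0)p_x(t))\big|\leq Ct^{-1/2+\delta}.
\]
\end{theorem}

For $P=0$, nonlinear fluctuating hydrodynamics predicts diffusive sound peaks \cite{Spohn}, so the exponent $1/2$ is expected to be optimal.

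For BBM without cutoff, we obtain two weaker statements. In equilibrium, the oscillations disappear once $\varepsilon$ is averaged over a window of relative width much larger than $1/t$.

\begin{theorem}\label{th:avg}
Let $N=\infty$, $\xi\neq0$ and $\delta>0$. We write $n=n^\varepsilon$. There exists $C$ such that for all $\theta\in\mathcal C^1_c((0,\varepsilon_0))$ and $t\geq1$,
\[
\Big|\int\theta(\varepsilon)\,\partial_tn^\varepsilon(t,\xi)\,d\varepsilon\Big|
\leq\frac{C}{t^{1/2-\delta}}\int\frac{|\theta|}{\varepsilon}\,d\varepsilon+\frac Ct\int|(\varepsilon\theta)'|\,d\varepsilon .
\]
\end{theorem}

The last result concerns initial data that are not in equilibrium. Let $U_L$ be one of the following.
\begin{itemize}
\item[(a)] The solution to \eqref{chain} on the ring of sites $|x|\leq\pi L$. The initial variables are independent. The $r_x$ share a non-degenerate Gaussian law, and so do the $p_x$.
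\item[(b)] The solution to the exact equation \eqref{BBM}, with $\varepsilon>0$ fixed. The datum is that of \eqref{BBMN} with $\varphi_N$ replaced by a compactly supported $\varphi$ such that $\varphi(0)\neq0$. We assume that $\varphi$ is the symbol of a real kernel $\rho$, with $\rho$ and $\rho'$ localised.
\end{itemize}
Given bounded Lipschitz functions $F,G$ of finitely many values of the field, we set $c_L(t)=\E\big(F(U_L(0))G(U_L(t))\big)$.

\begin{theorem}\label{th:out}
In case (a), set $\gamma=1/(4m)$. In case (b), assume that for some $\kappa\in(0,1]$,
\begin{equation}\label{trough}
\sup_{L\geq1}\E\big(\max(-U_L(t,0),0)^3\big)\leq C(1+t)^{1-\kappa}\quad\text{for all }t\geq0,
\end{equation}
and set $\gamma=\kappa/24$. Then, there exists $C$ such that for all $t\geq1$,
\[
\sup_{L\geq1}\ \sup_{0\leq\tau\leq t^\gamma}|c_L(t+\tau)-c_L(t)|\leq Ct^{-\gamma}.
\]
\end{theorem}

Hence, in case (a), the statistics display no persistent recurrence with a fixed period, whatever the size of the chain. In case (b), the same is true unless the troughs grow so fast that \eqref{trough} fails for every $\kappa$.

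\begin{remark}
We fall short of a complete answer for \eqref{BBM} in three respects. Theorem \ref{th:main} needs $N<\infty$, and we do not know how to prove \eqref{trough}. We do not exclude a static part $Z(\xi)>0$, so ergodicity in the frame $c=0$ remains open. Finally, we bound the damping from below, but we do not identify its rate.
\end{remark}

We now explain the proof. The linear term of BBM is a by-product of the nonlinear one: $v=u+\frac1{2\varepsilon}$ solves $\partial_tv+\varepsilon W_N(v^2)=0$. Multiplying $v$ by $\lambda$ thus amounts to multiplying time by $\lambda$. On a box of size $L$ the datum has $O(L)$ degrees of freedom, so this barely changes its law if $|\lambda-1|\ll L^{-1/2}$. At time $t$, the correlations only see a box of size about $t$. Therefore, they cannot vary on time scales shorter than $\sqrt t$. The argument tolerates an exponential sensitivity to the datum, because the symmetry is exact. The cutoff is needed because, for $N=\infty$, Gaussian measures of different amplitudes are mutually singular on every interval.

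In finite dimension, dephasing by a random amplitude is the classical phase mixing. Applying a symmetry in a large region at a small cost in entropy is the idea behind Pfister's proof of the Mermin-Wagner theorem \cite{Pfister}. Rescalings of time were used in this spirit for one-dimensional Markov systems by Mountford \cite{Mountford} and by Ram\'irez and Varadhan \cite{RV}. Combining a light cone with the fluctuations of conserved quantities is the method of \cite{Prosen,Doyon}. Our light cone estimate adapts the arguments of \cite{LLL,BCDM}.

The paper is organised as follows. In Section \ref{sec:box}, we compare the flows in boxes of different sizes and on the line. In Section \ref{sec:scale}, we rescale the time in a finite box. In Section \ref{sec:proof}, we put the two together.

\subsection{Notations}

\begin{notation}[Fourier transform]
On the torus, $\hat u(\xi)=(2\pi L)^{-1/2}\int_{L\T}u(x)e^{-ix\xi}dx$ for $\xi\in\frac1L\Z$. The symbol of a kernel $k$ on $\R$ is $\int k(x)e^{-ix\xi}dx$. Functions on $L\T$ are seen as periodic functions on $\R$.
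\end{notation}

\begin{notation}[Constants]
Constants may depend on $\chi$, $\varepsilon_0$, the observables and the exponents involved. They do not depend on $N$, $L$, $t$ or $x$, nor on $\varepsilon$ except in Subsection \ref{subsec:out}. We write $O(L^{-\infty})$ for a quantity bounded by $C_bL^{-b}$ for every $b$.
\end{notation}

We use the Landau-Kolmogorov inequality. On an interval $J$, in supremum norm and for $0<j<l$,
\begin{equation}\label{LK}
\|h^{(j)}\|\leq C\big(\|h\|^{1-j/l}\|h^{(l)}\|^{j/l}+|J|^{-j}\|h\|\big).
\end{equation}

\section{The large box limit}\label{sec:box}

\subsection{The periodic flow}

Let $\rho_N$ and $k_N$ be the kernels with symbols $\varphi_N$ and $-i\omega_N$, and let $f(u)=u+\varepsilon u^2$. The equation reads $\partial_tu=k_N*f(u)$. We have
\[
\rho_\infty(x)=e^{-x}\mathbf 1_{x>0},\qquad k_\infty(x)=\tfrac12\,\mathrm{sgn}(x)e^{-|x|}.
\]
With $\check\chi_N=N\check\chi(N\cdot)$, we also have
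\[
\rho_N=\check\chi_N*\rho_\infty,\qquad k_N=\check\chi_N*\check\chi_N*k_\infty,\qquad \rho_N'=\check\chi_N-\rho_N .
\]
Since $|x|^a\leq|x-y|^a+|y|^a$, the functions $\rho_N$, $k_N$ and $\mathbf 1_{|x|\geq1}\rho_N'$ are localised uniformly in $N\in[1,\infty]$.

We build all the data from a single white noise $dB$ on $\R$, by setting
\[
g_n=\frac1{\sqrt{2\pi L}}\int_{-\pi L}^{\pi L}e^{-iny/L}dB(y),\qquad u^0(x)=\int\rho_N(x-y)\,dB(y).
\]

\begin{lemma}\label{lem:data}
For all $r\geq1$ and $a<1$, we have for $L\geq1$ and $y\in\R$,
\[
\E\sup_{|x-y|\leq1}|u_L(0,x)|^r\leq C,\qquad \E\sup_{|x|\leq3L}|u_L(0,x)-u^0(x)|\leq Ce^{-L^a}.
\]
\end{lemma}

\begin{proof}
As $|\varphi_N(\xi)|^2\leq(1+\xi^2)^{-1}$, the Gaussian field $u_L(0)$ has a bounded variance and satisfies $\E|u_L(0,x)-u_L(0,y)|^2\leq C|x-y|$. The same is true of $u^0$. Kolmogorov's criterion gives the first bound, and the second one for $L\leq10$.

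By the Poisson summation formula, $u_L(0,x)-u^0(x)$ is the integral against $dB(y)$ of
\[
\mathbf 1_{|y|<\pi L}\sum_{l\neq0}\rho_N(x-y+2\pi Ll)-\mathbf 1_{|y|\geq\pi L}\,\rho_N(x-y).
\]
For $|x|\leq3L$, all the arguments of $\rho_N$ have modulus at least $L/10$. For $L\geq10$, this kernel and its derivative in $x$ are therefore $O(e^{-L^{a'}})$ in $L^2(dy)$, for every $a'<1$. We conclude by the Sobolev embedding on $[-3L,3L]$.
\end{proof}

\begin{proposition}\label{prop:per}
For $N\in[1,\infty]$, the problem \eqref{BBMN} has almost surely a unique global continuous solution. Its law is invariant under space and time translations.
\end{proposition}

\begin{proof}
The equation is an ordinary differential equation in $\mathcal C(L\T)$ with a locally Lipschitz vector field, which gives uniqueness. The invariance under space translations is inherited from the datum.

Assume that $N<\infty$. The equation preserves the finite-dimensional space of real fields with frequencies in $\{\varphi_N\neq0\}$. In the coordinates $\hat u(n/L)=\varphi_N(n/L)g_n$, it becomes
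\[
\dot g_n=-i\frac nL\,\overline{\varphi_N(n/L)}\;\widehat{f(u)}(n/L).
\]
This system is Hamiltonian, with Hamiltonian $\int(u^2/2+\varepsilon u^3/3)$ and a constant Poisson structure. Hence, it preserves the Lebesgue measure. Moreover,
\[
\frac12\frac d{dt}\sum_n|g_n|^2=\int_{L\T}f(u)\,\partial_xu=0 .
\]
The flow is therefore global and preserves the Gaussian measure.

We now let $N\to\infty$ with $L$ fixed. The data converge uniformly, almost surely, and $k_N\to k_\infty$ in $L^1$. Let $u,\tilde u$ be the solutions corresponding to $N,\tilde N$, and let $h=1+\|u\|_\infty+\|\tilde u\|_\infty$. By Gronwall's lemma,
\[
\sup_{|s|\leq t}\|u(s)-\tilde u(s)\|_\infty\leq e^{C\int_{-t}^th}\Big(\|u(0)-\tilde u(0)\|_\infty+C\|k_N-k_{\tilde N}\|_{L^1}\int_{-t}^th^2\Big).
\]
By stationarity and Lemma \ref{lem:data}, $\E\int_{-t}^th^2$ is bounded uniformly in $N,\tilde N$. Hence, the solutions converge in probability, locally uniformly in time, to a stationary solution for $N=\infty$.
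\end{proof}

\subsection{Comparison between two solutions}

The next lemma covers both models. The space variable ranges over $\R$ or $\Z$, the unknown may be vector-valued, and $k$ is a localised kernel, possibly matrix-valued.

\begin{lemma}\label{lem:cone}
Let $a\in(0,1)$ and $t,L,M\geq1$. Let $u,\tilde u$ be two random continuous solutions to $\partial_tu=k*f(u)$ on $[-t,t]$. Let $h,\ell$ be nonnegative continuous random fields such that
\[
|f(u)-f(\tilde u)|\leq\ell\,|u-\tilde u|,\qquad |u-\tilde u|+|f(u)-f(\tilde u)|\leq h .
\]
Assume that for all $y$ and all $|s|\leq t$,
\[
\E\sup_{|x-y|\leq1}h(s,x)\leq M,\qquad \E\sup_{|x|\leq3L}|u-\tilde u|(0,x)\leq Me^{-L^a/2}.
\]
Set $\Lambda=\int_{-t}^t\sup_{|x|\leq3L}\ell(s,x)\,ds$. There exist $c_0,C>0$, depending only on $a$ and on the localisation constants of $k$, such that
\begin{equation}\label{cone}
\PP\Big(\sup_{|s|\leq t,\ |x|\leq2L}|u-\tilde u|>e^{-L^a/8}\Big)\leq\PP(\Lambda>c_0L^a)+CMte^{-L^a/4}.
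\end{equation}
If in addition $\E\sup_{|x-y|\leq1}\ell(s,x)^q\leq M_q$ for some $q\geq1$ and all $s,y$, then
\begin{equation}\label{cone2}
\PP(\Lambda>c_0L^a)\leq C_qM_q\,L\,(t/L^a)^q .
\end{equation}
\end{lemma}

\begin{proof}
Set $w(x)=\exp(-(|x|-2L)_+^a)$, so that $w(x)\leq e^{|x-y|^a}w(y)$. Set
\[
D(s)=\sup_xw(x)|u-\tilde u|(s,x),\qquad Y(s)=\sup_{|x|\geq3L}w(x)h(s,x).
\]
Summing over unit intervals, we get $\E Y(s)\leq CMe^{-L^a/2}$, and then $\E D(0)\leq CMe^{-L^a/2}$. In particular, $D$ is almost surely integrable in time.

The function $|k(x)|e^{|x|^a}$ is integrable. We subtract the integral equations, and we separate the regions $|y|\leq3L$ and $|y|\geq3L$ in the convolution. For $0\leq s\leq t$, this gives
\[
D(s)\leq D(0)+C_1\int_0^s\Big(D(s')\sup_{|y|\leq3L}\ell(s',y)+Y(s')\Big)ds'.
\]
Negative times are similar. By Gronwall's lemma,
\[
\sup_{|s|\leq t}D(s)\leq e^{C_1\Lambda}\Big(D(0)+C_1\int_{-t}^tY\Big).
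\]
By Markov's inequality, the last factor exceeds $e^{-L^a/4}$ with probability at most $CMte^{-L^a/4}$. This proves \eqref{cone} with $c_0=1/(8C_1)$.

Finally, covering $[-3L,3L]$ by unit intervals and using H\"older's inequality in time, we get $\E\Lambda^q\leq C_qt^qLM_q$. This gives \eqref{cone2}.
\end{proof}

\subsection{The flow on the line}

We write $C^L_{F,G}(t,x)$ for the covariance $C_{F,G}(t,x)$ computed with $u_L$ in place of $u$.

\begin{proposition}\label{prop:line}
Let $N\in[1,\infty]$. As $L\to\infty$, the field $u_L$ converges in probability, locally uniformly on $\R^2$, to a solution $u$ with $u(0)=u^0$. This solution is stationary in space and time, and it is a measurable function of $u(0)$.

Moreover, $C_{F,G}$ and $C^L_{F,G}$ are smooth in $t$, with bounded derivatives. For all $j\geq0$ and $\delta\in(0,1)$, we have
\begin{align}
\partial_t^j\big(C_{F,G}-C^L_{F,G}\big)(t,x)&=O(L^{-\infty})&&\text{if }|t|\leq L^{1-\delta}\text{ and }|x|\leq\pi L,\label{approx}\\
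\partial_t^jC_{F,G}(t,x)&=O(|x|^{-\infty})&&\text{if }|t|\leq|x|^{1-\delta}\text{ and }|x|\geq1.\label{cluster}
\end{align}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:cone} to $u=u_L$ and $\tilde u=u_{L'}$, for $L'\geq L$, with
\[
\ell=C(1+|u|+|\tilde u|),\qquad h=C(1+|u|+|\tilde u|)^2 .
\]
By Lemma \ref{lem:data} and stationarity, $M$ and all the $M_q$ are constants. We take $t=L^{1-\delta}$, $a>1-\delta$ and $q$ arbitrarily large. The right-hand side of \eqref{cone} is then $O(L^{-\infty})$.

This proves the convergence. Stationarity and the moment bounds pass to the limit. Thanks to these bounds, so does the integral equation. By H\"older's inequality, we also get for every $r\geq1$,
\begin{equation}\label{Lr}
\|u(t,x)-u_L(t,x)\|_{L^r(\Omega)}=O(L^{-\infty})\qquad\text{if }|t|\leq L^{1-\delta}\text{ and }|x|\leq2L.
\end{equation}

Letting $L\to\infty$ in Lemma \ref{lem:cone} shows that two solutions with these moment bounds and the same datum are equal. We apply this to two copies of $u$ that are independent conditionally on $u(0)$, and deduce that $u$ is a function of $u(0)$. By uniqueness, this function commutes with space translations.

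Since $\partial_t^{j+1}u=k_N*\partial_t^jf(u)$, an induction on $j$ shows that $t\mapsto u(t,x)$ is smooth with values in every $L^r(\Omega)$, with derivatives bounded uniformly in $(t,x)$. The same holds for $u_L$. This gives the smoothness of the covariances and the bounds on their derivatives. By \eqref{LK} on unit intervals, and since $\delta$ is arbitrary, it is now enough to prove \eqref{approx} and \eqref{cluster} for $j=0$ and for large $L$ and $|x|$.

We have $C_{F,G}(t,x)=\Cov(F(0,-x/2),G(t,x/2))$, and likewise for $C^L_{F,G}$. If $|x|\leq\pi L$, all the points involved lie in $[-2L,2L]$. Hence, \eqref{approx} follows from \eqref{Lr}.

For \eqref{cluster}, we use \eqref{Lr} with $L=|x|/7$ and $\delta/2$. Up to $O(|x|^{-\infty})$ in $L^2(\Omega)$, the variable $F(0,0)$ is a function of the noise in $[-\pi L,\pi L]$. By translation, $G(t,x)$ is up to the same error a function of the noise in $[x-\pi L,x+\pi L]$. These intervals are disjoint, so the two approximations are independent.
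\end{proof}

By \eqref{cluster}, $\hat C_{F,G}$ is well defined, continuous, and smooth in $t$. By \eqref{approx} and \eqref{cluster}, for $\xi\in\frac1L\Z$,
\begin{equation}\label{nL}
\partial_t^j\big(n-n_L\big)(t,\xi)=O(L^{-\infty})\qquad\text{if }|t|\leq L^{1-\delta}.
\end{equation}

Let $\tau_x$ be the space translation. For linear combinations $A,A'$ of variables of the form $F(t,0)$, we set
\[
\an{A,A'}_\xi=\int e^{-i\xi x}\Cov(\bar A,\tau_xA')\,dx .
\]
This is the limit as $R\to\infty$ of $\frac1{2R}\E(\overline{A_R}A'_R)$, where $A_R=\int_{-R}^Re^{-i\xi x}(\tau_xA-\E A)\,dx$. It is therefore a nonnegative Hermitian form, invariant under time translations. By the Cauchy-Schwarz inequality and Bochner's theorem, we get
\begin{equation}\label{bochner}
|\hat C_{F,G}(t,\xi)|\leq C,\qquad \hat C_{F,F}(t,\xi)=\int e^{-it\nu}\,\sigma^F_\xi(d\nu),
\end{equation}
where $\sigma_\xi^F$ is a positive measure. Its moments are bounded uniformly, by \eqref{cluster} at $t=0$.

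\section{Rescaling the time}\label{sec:scale}

We first estimate the cost of a dilation, allowing complex factors.

\begin{lemma}\label{lem:weight}
Let $z$ be a Gaussian vector in $\R^d$ with mean $b$ and identity covariance, and let $\Gamma$ be its density. Set $\mathcal R_\mu=\mu^d\,\Gamma(\mu z)/\Gamma(z)$. For $\mu\in\mathbb C$ such that $|\mu-1|\leq1/10$, we have
\[
\E|\mathcal R_\mu|^2\leq\exp\big(C|\mu-1|^2(d+|b|^2)\big).
\]
\end{lemma}

\begin{proof}
Both sides factorise, so we may assume that $d=1$. We write $z=b+g$ and $\zeta=\mu-1$. Then,
\[
\mathcal R_\mu=\mu\exp\big(\tfrac12g^2-\tfrac12(\mu g+\zeta b)^2\big).
\]
Set $A=2\re\mu^2-1\geq1/2$. A Gaussian integration gives
\[
\E|\mathcal R_\mu|^2=|\mu|^2A^{-1/2}\exp\Big(\Big(\frac{2(\re(\mu\zeta))^2}{A}-\re\zeta^2\Big)b^2\Big).
\]
We have $|\mu|^2=1+2\re\zeta+O(|\zeta|^2)$ and $A=1+4\re\zeta+O(|\zeta|^2)$. Hence, the prefactor is $1+O(|\zeta|^2)$, and the result follows.
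\end{proof}

Let $N<\infty$ and $v=u_L+\frac1{2\varepsilon}$. We write $\hat v(0,n/L)=\varphi_N(n/L)z_n$ for the $n$ such that $\varphi_N(n/L)\neq0$. The real coordinates $z_0$, $\sqrt2\,\re z_n$ and $\sqrt2\,\mathrm{Im}\,z_n$, $n\geq1$, form a Gaussian vector $z$ as in Lemma \ref{lem:weight}, with
\begin{equation}\label{I}
d\leq CNL,\qquad |b|^2=\frac{\pi L}{2\varepsilon^2}.
\end{equation}
Given an observable $F$, we set
\[
F^\mu(u)=F\Big(\mu u+\frac{\mu-1}{2\varepsilon}\Big).
\]

\begin{proposition}\label{prop:scale}
Let $N<\infty$. For $\lambda>0$ and $\mu=1/\lambda$, we have
\begin{equation}\label{identity}
\E\big(F(u_L(0))\,G(u_L(\lambda t))\big)=\E\big(\mathcal R_\mu\,F^\mu(u_L(0))\,G^\mu(u_L(t))\big).
\end{equation}
Consequently, for all $j\geq1$, $L\geq1$, $t>0$ and $x\in\R$,
\begin{equation}\label{boxbound}
|\partial_t^jC^L_{F,G}(t,x)|\leq C\Big(\frac{L(N+\varepsilon^{-2})}{t^2}\Big)^{j/2}.
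\end{equation}
\end{proposition}

\begin{proof}
We have $u+\varepsilon u^2=\varepsilon v^2-\frac1{4\varepsilon}$, and $W_N$ vanishes on constants. Hence, $\partial_tv+\varepsilon W_N(v^2)=0$. We write $v(t;z)$ for the solution whose datum has coordinates $z$. By homogeneity and uniqueness, $v(t;\lambda z)=\lambda v(\lambda t;z)$. In other words,
\[
v(0;z)=\mu\,v(0;\lambda z),\qquad v(\lambda t;z)=\mu\,v(t;\lambda z).
\]
We insert this in the left-hand side of \eqref{identity} and change the variable $z$ into $\mu z$. This produces the weight $\mathcal R_\mu$. Since $\mu v-\frac1{2\varepsilon}=\mu u+\frac{\mu-1}{2\varepsilon}$, we get \eqref{identity}.

Set $I=L(N+\varepsilon^{-2})\geq1$ and consider the complex disc $|\lambda-1|\leq\frac1{20}I^{-1/2}$. On this disc, $\|\mathcal R_\mu\|_{L^2(\Omega)}\leq C$ by Lemma \ref{lem:weight} and \eqref{I}. We also have $|\mu-1|\leq\varepsilon$, so the polynomials $F^\mu$ and $G^\mu$ have bounded coefficients. By stationarity,
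\[
\big\|F^\mu(u_L(0))\,G^\mu(u_L(t,\cdot+x))\big\|_{L^2(\Omega)}\leq C
\]
uniformly in $t$ and $x$. The right-hand side of \eqref{identity}, with $G$ translated by $x$, is thus a bounded holomorphic function of $\lambda$ on the disc. For real $\lambda$, it equals $C^L_{F,G}(\lambda t,x)$ plus a constant. Cauchy's inequality at $\lambda=1$ gives $t^j|\partial_t^jC^L_{F,G}(t,x)|\leq CI^{j/2}$.
\end{proof}

\section{Proof of the results}\label{sec:proof}

\subsection{The truncated equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\delta'\in(0,1)$ be small and let $t\geq1$. We set
\[
L=(2t)^{1/(1-\delta')},\qquad \vartheta=\frac{\sqrt{L(N+\varepsilon^{-2})}}{t}\geq t^{-1/2}.
\]
Let $s\in[t,2t]$ and $l\geq1$. For $|x|\leq\pi L$, we have $|\partial_s^lC_{F,G}(s,x)|\leq C\vartheta^l$ by \eqref{approx} and \eqref{boxbound}. For $|x|\geq\pi L$, we use \eqref{cluster}. Integrating in $x$, we obtain
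\[
|\partial_s^l\hat C_{F,G}(s,\xi)|\leq CL\vartheta^l .
\]
We interpolate between this bound and \eqref{bochner}, using \eqref{LK} on $[t,2t]$. For $l>j$, we get
\[
|\partial_t^j\hat C_{F,G}(t,\xi)|\leq C\big(L^{j/l}\vartheta^j+t^{-j}\big)\leq C\Big(\frac{L^{1+2/l}(N+\varepsilon^{-2})}{t^2}\Big)^{j/2}.
\]
It remains to take $\delta'$ small and $l$ large, so that $L^{1+2/l}\leq Ct^{1+\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Let $F$ be a local observable. The finite measure $\nu^j\sigma^F_\xi(d\nu)$ has Fourier transform $i^j\partial_t^j\hat C_{F,F}(t,\xi)$. By Theorem \ref{th:main}, and since $\hat C_{F,F}(-t,\xi)=\overline{\hat C_{F,F}(t,\xi)}$, this transform is $O(|t|^{-j/2+\delta})$ for every $\delta>0$. As $j$ is arbitrary, we deduce that
\begin{equation}\label{decomp}
\sigma_\xi^F=Z^F(\xi)\,\delta_0+S^F(\xi,\nu)\,d\nu,\qquad S^F(\xi,\cdot)\in\mathcal C^\infty(\R^*).
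\end{equation}
We take $F=u$ and $j=3$. The moments of $\sigma^u_\xi$ are bounded, so for $\delta<1/3$,
\[
|\nu|^3S(\xi,\nu)\leq C\int_0^\infty\min\Big(1,\frac{N+\varepsilon^{-2}}{t^{1-\delta}}\Big)^{3/2}dt\leq C(N+\varepsilon^{-2})^{1/(1-\delta)} .
\]
This is the announced bound on $S$, after a change of $\delta$.

We now write $\omega=\omega_N(\xi)$ and assume that $\omega\neq0$. The equation and the stationarity give, for every local observable $G$,
\[
\partial_t\hat C_{G,u}=-i\omega\,\hat C_{G,f},\qquad \partial_t\hat C_{u,G}=-i\omega\,\hat C_{f,G}.
\]
Hence, $\hat C_{f,f}=-\omega^{-2}\partial_t^2n$, which we bound by Theorem \ref{th:main}. Since $u=f-\varepsilon u^2$, we also have
\[
n=\hat C_{u,f}-\varepsilon\hat C_{f,u^2}+\varepsilon^2\hat C_{u^2,u^2}
=\frac i\omega\,\partial_t\big(\hat C_{u,u}-\varepsilon\hat C_{u,u^2}\big)+\varepsilon^2\hat C_{u^2,u^2}.
\]
Theorem \ref{th:main} applies to the first term. For the second one, Wick's formula gives
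\[
|\hat C_{u^2,u^2}(t,\xi)|\leq\hat C_{u^2,u^2}(0,\xi)\leq2\int C_{u,u}(0,x)^2dx\leq\frac1\pi\int\frac{d\eta}{(1+\eta^2)^2}=\frac12 .
\]
This proves the bound on $n$. By the Riemann-Lebesgue lemma, $n(t,\xi)\to Z(\xi)$ as $t\to\infty$, and thus $Z(\xi)\leq\varepsilon^2/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mix}]
By Proposition \ref{prop:line}, space and time translations act on $L^2$ of the law of $u(0)$ as a unitary group with two parameters. This law is Gaussian, so local observables are dense. The group is strongly continuous on them, hence everywhere.

Let $F$ be a local observable. The function $\hat C_{F,F}(0,\cdot)$ is nonnegative, and it is the Fourier transform of a continuous integrable function. It is therefore integrable. By Fourier inversion and \eqref{bochner},
\[
\Cov\big(F(0,0),F(t,ct)\big)=\frac1{2\pi}\iint e^{it(c\xi-\nu)}\,\sigma^F_\xi(d\nu)\,d\xi .
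\]
The spectral measure of $F-\E F$ is thus the image of $\frac1{2\pi}\sigma^F_\xi(d\nu)\,d\xi$ under $(\xi,\nu)\mapsto c\xi-\nu$. By \eqref{decomp}, the part $S^F\,d\nu\,d\xi$ has an absolutely continuous image. The image of $Z^F(\xi)\,d\xi\otimes\delta_0$ is absolutely continuous if $c\neq0$, and it is an atom at $0$ if $c=0$. The vectors whose spectral measure has one of these two forms make up, in each case, a closed subspace. We conclude by density.
\end{proof}

\subsection{The chain}

\begin{proof}[Proof of Theorem \ref{th:chain}]
The chain has the form of Lemma \ref{lem:cone} on $\Z$, with $u=(r,p)$, $f(u)=(p,V'(r))$ and $k$ finitely supported. We define $u_L$ by repeating periodically the initial variables of the sites $|x|\leq\pi L$. The periodic flow preserves the Lebesgue measure, the energy and $\sum r_x$. Hence, it is global and preserves the equilibrium measure, whose moments are all finite. For $L'\geq L$, the data of $u_L$ and $u_{L'}$ coincide on $|x|\leq3L$.

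The proof of Proposition \ref{prop:line} then applies, with $\ell$ and $h$ polynomial in $|u|+|\tilde u|$, and with $x/2$ rounded to an integer. It gives the infinite chain, together with \eqref{approx}, \eqref{cluster} and \eqref{bochner}.

If $(r,p)$ is a solution and $\lambda>0$, then so is
\[
\big(\mu^{-1}r(\lambda t),\ \mu^{-m}p(\lambda t)\big),\qquad \mu=\lambda^{-1/(m-1)}.
\]
Hence, \eqref{identity} holds with $F^\mu(r,p)=F(\mu r,\mu^mp)$, and with $\mathcal R_\mu$ the product over the sites of the ring of
\[
\mathcal R^1_\mu(r,p)=\mu^{m+1}\exp\Big(-\frac1T\Big[(\mu^{2m}-1)\Big(\frac{p^2}2+V(r)\Big)+(\mu-1)Pr\Big]\Big).
\]
Near $\mu=1$, the map $\mu\mapsto\mathcal R^1_\mu$ is holomorphic with values in $L^2(\Omega)$. We have $\E\mathcal R^1_\mu=1$ for real $\mu$, and thus for complex $\mu$. Therefore,
\[
\E|\mathcal R_\mu^1|^2=1+\E|\mathcal R^1_\mu-1|^2\leq1+C|\mu-1|^2,
\]
and $\E|\mathcal R_\mu|^2\leq\exp(CL|\mu-1|^2)$. Cauchy's inequality on a disc of radius $cL^{-1/2}$ gives \eqref{boxbound}, with a constant in place of $N+\varepsilon^{-2}$. The first estimate follows as in the proof of Theorem \ref{th:main}.

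Finally, $\dot r_x=p_{x+1}-p_x$ and the stationarity give $\partial_t^2\hat C_{r,r}=-4\sin^2(\xi/2)\,\hat C_{p,p}$. For $|\xi|\leq\pi$, we deduce that
\[
|\hat C_{p,p}(t,\xi)|\leq C\min\big(1,\ \xi^{-2}t^{-1+2\delta}\big).
\]
Integrating in $\xi$ gives the second estimate.
\end{proof}

\subsection{The equation without cutoff in equilibrium}

\begin{proof}[Proof of Theorem \ref{th:avg}]
We may assume that $\delta<1/2$. We choose $L$ such that $\xi\in\frac1L\Z$ and $t^{1+2\delta}\leq L\leq t^{1+2\delta}+1/|\xi|$. By \eqref{nL}, it is enough to prove the estimate for $n_L^\varepsilon$.

Let $u$ solve \eqref{BBM} with parameter $\varepsilon/\lambda$. Then, $u(\lambda t)+\frac{\lambda-1}{2\varepsilon}$ solves it with parameter $\varepsilon$. This transformation leaves the nonzero initial modes unchanged, and it shifts $g_0$ by
\[
\beta=\frac{(\lambda-1)\sqrt{2\pi L}}{2\varepsilon}.
\]
Let $X^\varepsilon=\overline{\hat u_L(0,\xi)}\,\hat u_L(t,\xi)$, computed with parameter $\varepsilon$. We obtain
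\[
n_L^{\varepsilon/\lambda}(\lambda t,\xi)=\E\big(e^{\beta g_0-\beta^2/2}X^\varepsilon\big).
\]
For $\lambda$ close to $1$, a change of variable in $\varepsilon$ gives
\[
\int\theta(\varepsilon)\,n_L^\varepsilon(\lambda t,\xi)\,d\varepsilon=\int\frac1\lambda\,\theta\Big(\frac\varepsilon\lambda\Big)\,\E\big(e^{\beta g_0-\beta^2/2}X^\varepsilon\big)\,d\varepsilon .
\]
We differentiate at $\lambda=1$ and get
\[
t\int\theta\,\partial_tn_L^\varepsilon\,d\varepsilon=-\int(\varepsilon\theta)'\,\E X^\varepsilon\,d\varepsilon+\sqrt{2\pi L}\int\frac{\theta}{2\varepsilon}\,\E(g_0X^\varepsilon)\,d\varepsilon .
\]
By stationarity and the Cauchy-Schwarz inequality, $\E|X^\varepsilon|^2\leq\E|\hat u_L(0,\xi)|^4\leq2$. The result follows.
\end{proof}

\subsection{Initial data out of equilibrium}\label{subsec:out}

\begin{proof}[Proof of Theorem \ref{th:out}]
We may assume that $t$ is large. In case (a), the conservation of the energy gives global solutions and
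\begin{equation}\label{aprioria}
\E\big(p_x(s)^2+r_x(s)^{2m}\big)\leq C.
\end{equation}
In case (b), the quantities $\int(u^2+u_x^2)$ and $\int(u^2/2+\varepsilon u^3/3)$ are conserved, and the first one gives global solutions. By translation invariance,
\begin{equation}\label{apriorib}
\E\big(U_L^2+(\partial_xU_L)^2\big)(s,x)\leq C,\qquad \big|\E\,U_L(s,x)^3\big|\leq C.
\end{equation}
These bounds are uniform in $s$, $x$ and $L$.

\medskip
\noindent\emph{Step 1: small boxes.} The proof of \eqref{identity} uses only the scaling symmetry and the fact that the datum is a Gaussian vector in a finite-dimensional space. It therefore applies in both cases, and to bounded observables. In case (b), we have $d+|b|^2\leq CL$, because $\varphi$ is compactly supported and $\varphi(0)\neq0$. In case (a), we use Lemma \ref{lem:weight} for the $r_x$ with the factor $\mu$, and for the $p_x$ with the factor $\mu^m$. In both cases, if $|\lambda-1|\sqrt L$ is small enough,
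\[
\E|\mathcal R_\mu-1|^2=\E\mathcal R_\mu^2-1\leq C|\lambda-1|^2L .
\]
Since $F$ and $G$ are Lipschitz, \eqref{aprioria} and \eqref{apriorib} show that replacing $F^\mu,G^\mu$ by $F,G$ costs $C|\lambda-1|$. With $\lambda=1+\tau/t$, we get
\begin{equation}\label{small}
|c_L(t+\tau)-c_L(t)|\leq C\,\frac{\tau\sqrt L}t .
\end{equation}
This also holds when the right-hand side is not small, as $c_L$ is bounded.

We set $L_0=t^{2-4\gamma}$. If $L\leq L_0$ and $\tau\leq t^\gamma$, the right-hand side of \eqref{small} is at most $Ct^{-\gamma}$. It remains to prove that
\begin{equation}\label{large}
|c_L(s)-c_{L_0}(s)|\leq Ct^{-\gamma}\qquad\text{for all }L\geq L_0\text{ and }0\leq s\leq2t.
\end{equation}
We compare $U_L$ and $U_{L_0}$ by Lemma \ref{lem:cone}, with $L_0$ in place of $L$ and on the time interval $[0,2t]$, to which its proof applies as well. As $F$ and $G$ are bounded and Lipschitz, it is enough to show that the right-hand side of \eqref{cone} is $O(t^{-\gamma})$.

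\medskip
\noindent\emph{Step 2: large boxes in case (b).} The second bound of Lemma \ref{lem:data} holds with $\rho$ in place of $\rho_N$, with the same proof. By \eqref{trough} and \eqref{apriorib}, $\E|U_L(s,x)|^3\leq Ct^{1-\kappa}$ for $0\leq s\leq2t$. On an interval $J$ of length $2$, we have
\[
\sup_J|u|^{5/2}\leq C\int_J|u|^{3/2}\big(|u|+|u_x|\big).
\]
By the Cauchy-Schwarz inequality, $\E\sup_J|U_L(s)|^{5/2}\leq Ct^{(1-\kappa)/2}$. We choose $\ell$ and $h$ as in the proof of Proposition \ref{prop:line}. Then, $M$ and $M_{5/2}$ are at most $Ct^{(1-\kappa)/2}$, and \eqref{cone2} gives
\[
\PP(\Lambda>c_0L_0^a)\leq Ct^{(1-\kappa)/2}L_0\,(t/L_0^a)^{5/2}.
\]
Here, $L_0=t^{2-\kappa/6}$. As $a\to1$, the exponent of $t$ tends to $-\kappa/4<-\gamma$. We fix $a$ close to $1$, and \eqref{large} follows.

\medskip
\noindent\emph{Step 3: large boxes in case (a).} We couple the data so that they coincide on $|x|\leq3L_0$. We use the unknown $(Kr,p)$, for which $f=(Kp,V'(r))$ and the kernel is unchanged. We take
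\[
K=\frac{c_0L_0^a}{4t},\qquad \ell=K+\frac CK\big(|r|+|\tilde r|\big)^{2m-2}.
\]
For $a$ close to $1$ and $t$ large, we have $K\geq1$. By \eqref{aprioria}, we may take $M\leq CK$. The constant part of $\ell$ contributes $c_0L_0^a/2$ to $\Lambda$. By \eqref{aprioria} again, $(|r|+|\tilde r|)^{2m-2}$ has a bounded moment of order $q=m/(m-1)$. Arguing as for \eqref{cone2}, we get
\[
\PP(\Lambda>c_0L_0^a)\leq CL_0\Big(\frac t{KL_0^a}\Big)^q\leq CL_0\Big(\frac t{L_0^a}\Big)^{2q}.
\]
Here, $L_0=t^{2-1/m}$. As $a\to1$, the exponent of $t$ tends to $-1/m<-\gamma$. This proves \eqref{large} and the theorem.
\end{proof}

\end{document}
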